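\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Hypercontractivity and KKL from One-Sided Expansion\\ via Regularized Witnesses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A KKL theorem explains a Boolean function of low influence by a small set of elements. On high dimensional expanders, dimension-free theorems of this kind have required expansion that is exponentially small in the dimension, and either two-sided expansion or a partite structure. We remove these requirements.

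We prove global hypercontractivity for every spectrally independent distribution, with no assumption on its marginals. We also prove a dimension-free KKL theorem for every one-sided $O(1/n)$-local spectral expander of rank $n$. If a Boolean function has total influence at most $t$ times its variance, then conditioning on some face of size $O(t)$ gives an element influence $e^{-O(t)}$. Likewise, a non-expanding set is almost covered by links of small faces in which it is dense. These results hold for the bases of every matroid, and the expansion assumption is optimal up to a factor of $\log n$. The proof turns the regularized witness distribution of Kaufman and Pham, introduced for agreement testing, into a logarithmic Sobolev inequality.
\end{abstract}

\section{Introduction}

A KKL theorem turns a small boundary into local structure. Given a Boolean function on a family of sets, we resample one element of a random set and ask how often the value changes. If this is rare, the theorem finds a few elements that are responsible. On the Boolean cube it finds an influential coordinate. On a general simplicial complex, one hopes for a small face in whose link the function is dense, or has an influential element.

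The theorem on the cube is due to Kahn, Kalai and Linial~\cite{KKL}. Bourgain~\cite{FB} treated general product spaces. Keevash, Lifshitz, Long and Minzer~\cite{KLLM} obtained the optimal dependence on the influence by proving hypercontractivity for \emph{global} functions, those that are not concentrated on small links; see also~\cite{KLM}. Bafna, Hopkins, Kaufman and Lovett~\cite{BHKL} and Gur, Lifshitz and Liu~\cite{GLL} extended this theory to high dimensional expanders, and Hopkins~\cite{Hop25} sharpened it. These extensions treat the complex as a perturbation of a product space. They assume two-sided expansion or a partite structure, and their KKL theorems need an expansion parameter that is exponentially small in the rank.

Whether weak expansion suffices is the subject of recent work of Hopkins~\cite{Hop26}. That work gives a local-to-global principle for KKL theorems, and a dimension-dependent bound under weak two-sided expansion. Here we give a dimension-free answer under one-sided expansion of order $1/n$. We describe the results informally first, and state them in Section~\ref{subsec:statements}.

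\paragraph{Hypercontractivity from spectral independence.}
Spectral independence~\cite{ALO} is the basic spectral condition in the analysis of spin systems. Together with a lower bound on the marginals, it gives entropy factorization~\cite{CLV21}, and influence inequalities are known for mixing spin systems with bounded degrees and marginals~\cite{KLMM}. Without a marginal bound, ordinary hypercontractivity fails even for product measures. We show that its global version survives under spectral independence alone.

\paragraph{KKL from one-sided spectral expansion.}
Our KKL theorem concerns functions on the top faces, and its constants depend neither on the rank nor on the degrees. It applies to balanced functions as well as to small sets. For small sets it has the form of the theorem in~\cite{BHKL}, with one-sided expansion $O(1/n)$ in place of two-sided expansion $2^{-\Omega(n)}$. For Ramanujan complexes, a field of size quadratic in the rank is now enough.

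\paragraph{Bases of arbitrary matroids.}
Matroids are optimal one-sided expanders~\cite{ALOV}, but in general they are neither partite nor two-sided expanders. They satisfy a modified logarithmic Sobolev inequality~\cite{CGM}, which gives no information on the boundaries of sets. We show that a family of bases with a small boundary is always explained by a small independent set.

\paragraph{What is not proved.}
For a balanced function we find an element of large conditional influence. We do not prove Bourgain's booster statement about conditional expectations of balanced functions, which~\cite{Hop25} obtains under exponentially strong expansion. Our dependence on the norm exponent is also much weaker than the sharp one for product spaces~\cite{KLM}.

\subsection{Setup and statements of results}\label{subsec:statements}

\paragraph{Complexes and links.}
Let $X$ be a finite pure simplicial complex of rank $n$, so that top faces have $n$ elements. Write $X_k$ for the set of $k$-element faces, and let $\mu$ be a distribution of full support on $X_n$. Draw $K\sim\mu$, list its elements in uniformly random order as $x_1,\dots,x_n$, and put $S_k=\{x_1,\dots,x_k\}$. Functions on $X_k$ are integrated against the law $\mu_k$ of $S_k$. For $F:X_k\to\mathbb R$ and a face $P$ with $|P|\le k$, we write $\Ex[F\mid P]$ for the mean of $F(S_k)$ given $P\subseteq S_k$. For $f:X_n\to\mathbb R$, define $f_k:X_k\to\mathbb R$ by $f_k(S)=\Ex[f\mid S]$.

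The link $X^P$ carries the law of $K\setminus P$ given $P\subseteq K$. If $|P|=i\le n-2$, its \emph{link graph} is the law of $(x_{i+1},x_{i+2})$ given $S_i=P$. The \emph{nontrivial eigenvalues} of this graph are those of its random walk on functions of mean zero. Let $\alpha_i\ge0$ be the least nonnegative upper bound for these eigenvalues over all $i$-element faces.

For $\eta\ge1$, we call $X$ \emph{$\eta$-spectrally independent} if $\alpha_i\le\eta/(n-i-1)$ for all $i$. For $0\le\alpha<1$, we call it a \emph{one-sided $\alpha$-local spectral expander} if $\alpha_i\le\alpha$ for all $i$. In the second case we fix a number
\[
 \beta\ge(1-\alpha)^{-(n-1)}.
\]
Thus $\beta$ can be taken bounded when $\alpha=O(1/n)$ and $\alpha\le1/2$.

\begin{thm}[Main theorem; see Section~\ref{subsec:hyper}]\label{thm:hyper}
Let $X$ be $\eta$-spectrally independent, and let $q\ge2$, $R\ge1$ and $\gamma>0$. Suppose that $f:X_n\to\mathbb R$ satisfies $\Ex[f^2\mid P]^{1/2}\le\gamma R^{|P|}$ for every face $P$. Then
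\[
 \|f_k\|_q^q\le\gamma^{q-2}\|f\|_2^2
 \qquad\text{for all } k\le\rho n,\qquad
 \rho=\frac{e^{-16q}R^{-2q^2}}{64\eta}.
\]
\end{thm}

This is the form of global hypercontractivity used in~\cite{KLM}. By Jensen's inequality, the same bound holds for the noise operator that keeps $k$ random elements of a top face and resamples the rest.

\paragraph{Influences.}
For $x\in K$, put $D_xf(K)=f(K)-\Ex[f\mid K\setminus\{x\}]$. The \emph{total influence} is
\[
 I[f]=\Ex_K\sum_{x\in K}(D_xf(K))^2 .
\]
For $A\subseteq X_n$, the ratio $I[\mathbf 1_A]/\mu(A)$ is $n$ times the probability that the down-up walk leaves $A$ in one step from a random face of $A$. For Boolean $f$ and $x\in P$, the \emph{conditional influence}
\[
 \Inf_x(f\mid P)=\Ex\bigl[\,|D_xf|\bigm| P\,\bigr]
\]
is the probability that resampling $x$ in a random top face containing $P$ changes $f$.

\begin{thm}[KKL theorem; see Section~\ref{subsec:kkl}]\label{thm:kkl}
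Let $X$ be a one-sided $\alpha$-local spectral expander of rank $n\ge2$. Let $f:X_n\to\{0,1\}$ be nonconstant, with $I[f]\le t\Var f$ for some $t\ge1$. Then there are a face $P$ and an element $x\in P$ with
\[
 |P|\le Ct,\qquad \Inf_x(f\mid P)\ge e^{-Ct},
\]
where $C$ depends only on $\beta$.
\end{thm}

On the cube, conditioning on $P$ multiplies an influence by at most $2^{|P|}$. Hence Theorem~\ref{thm:kkl} gives a coordinate of influence $e^{-O(t)}$, and so contains the classical theorem.

\begin{thm}[Non-expanding sets are local; see Section~\ref{subsec:sets}]\label{thm:sets}
Let $X$ be a one-sided $\alpha$-local spectral expander. Let $A\subseteq X_n$ be nonempty, with $I[\mathbf 1_A]\le t\mu(A)$ for some $t\ge1$, and let $0<\eps\le1$.
\begin{enumerate}
\item Some face $P$ has $|P|\le(1+\eps)\beta t$ and $\mu(A\mid P)\ge e^{-Ct}$, where $C=C(\beta,\eps)$.
\item Apart from a set of measure $\eps\mu(A)$, every $K\in A$ contains a face $P$ with $|P|\le Ct/\eps$ and $\mu(A\mid P)\ge e^{-Ct/\eps}$, where $C=C(\beta)$.
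\end{enumerate}
\end{thm}

For matroids $\beta=1$, so all these constants are independent of the matroid.

\subsection{On the regularized witness technique}

The starting point is an idea of Kaufman and Pham~\cite{KP}. To analyze an agreement test, they expose the elements of a face until an error appears or a stopping clock of rate $a$ rings. A face with $m$ errors then produces a witness with probability $m/(m+a)$. They take square roots of the witness probabilities and study each of them in the link of its witness. The regularization allows a variance bound to compare the exposure on a sampled subface with the exposure on the whole face.

We use the same three ingredients: a regularized choice between a witness and a stop, square roots sent to links, and a variance bound. Our purpose is to repair the martingale proof of the logarithmic Sobolev inequality~\cite{LY,CGM}. In that proof one removes an element and replaces a function by its root mean square over that element. Two things go wrong here. First, an element that raises the function by a large factor costs an unbounded amount of entropy. Second, on a sparse complex the energy can grow. For the indicator of the edges at one vertex of a sparse graph, the step nearly doubles the energy, however well the graph expands.

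We therefore record an element as a witness, with amplitude $m/(m+2a)$, when it raises the function by an amount $m$ above a threshold $2a$. The recorded part moves to the link of that element, and only the remainder is averaged. Since this step is repeated a linear number of times, it cannot lose a constant factor. The new point is that if $a$ is tuned to be the norm of the remainder, the step preserves the norm and increases the energy by a factor of only $1+O(1/n)$. The witnesses collected along the way form the small face that we seek.

The remaining steps adapt known methods. Hypercontractivity follows by Gross's argument~\cite{Gross}, run in all links at once. The passage from the top to lower levels uses the inequalities of Kaufman and Oppenheim~\cite{KO} and Alev and Lau~\cite{AL}. Balanced functions are handled by a Bochner inequality as in~\cite{BCDP}, combined with the duality of Helffer and Sj\"ostrand~\cite{HS}.

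\paragraph{Organization.}
Section~\ref{sec:prelim} collects the spectral facts we need. Section~\ref{sec:main} proves the logarithmic Sobolev inequality and Theorem~\ref{thm:hyper}. Section~\ref{sec:kkl} proves Theorems~\ref{thm:kkl} and~\ref{thm:sets}. Section~\ref{sec:applications} gives applications and shows that the assumptions are nearly necessary.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, $0\log0=0$, and $s_+=\max(s,0)$. For $F:X_k\to\mathbb R$, define the energy
\[
 \cE_k(F)=k\,\Ex\Var(F(S_k)\mid S_{k-1}),
\]
with $\cE_0=0$. Thus $I=\cE_n$. A superscript $x$ indicates a quantity computed in the link of the element $x$, and $\Ex_x$ averages over $x\sim\mu_1$. We repeatedly use the exchangeability of $x_1,\dots,x_n$.

\subsection{Link graphs}

Consider a link of rank $m\ge2$, and an eigenfunction $g$ of its graph with mean zero, variance one and eigenvalue $\lambda$. The sum of $g$ over a random top face of the link has variance $m(1+(m-1)\lambda)$. Hence $\lambda\ge-1/(m-1)$. It follows that in an $\eta$-spectrally independent complex,
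\begin{equation}\label{eq:two-sided}
 |\lambda|\le2\eta/n\quad\text{for all nontrivial eigenvalues $\lambda$ of $X^P$, whenever } |P|\le n/2-1 .
\end{equation}
A one-sided $\alpha$-local spectral expander has $(n-1)\alpha\le\log\beta$, so it is $\beta$-spectrally independent. Its links are expanders with the same $\alpha$ and $\beta$.

\begin{lem}\label{lem:graph}
Let $(u,v)$ be an edge drawn from a link graph whose nontrivial eigenvalues are at most $\alpha\in[0,1)$. Let $F(u,v)$ be symmetric, and put $G(u)=\Ex[F\mid u]$. Then
\[
 \Var G\le\frac{1+\alpha}{1-\alpha}\,\Ex\Var(F\mid u).
\]
\end{lem}
\begin{proof}
We may assume $\Ex F=0$. By Cauchy--Schwarz,
\[
 \|G\|_2^2=\Ex\Bigl[F\cdot\frac{G(u)+G(v)}2\Bigr]\le\|F\|_2\sqrt{\frac{1+\alpha}2}\,\|G\|_2 .
\]
Thus $\|G\|_2^2\le\frac{1+\alpha}2\|F\|_2^2=\frac{1+\alpha}2(\|G\|_2^2+\Ex\Var(F\mid u))$, and we rearrange.
\end{proof}

\subsection{Moving between levels}

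For $f:X_n\to\mathbb R$, write
\[
 N_k=\|f_k\|_2^2,\qquad d_k=N_k-N_{k-1}\ge0,\qquad
 \Lambda_k=\frac{kd_k}{N_k}=\frac{\cE_k(f_k)}{\|f_k\|_2^2},
\]
where $\Lambda_k$ is defined when $N_k>0$. In that case $N_{k-1}=(1-\Lambda_k/k)N_k$. The following lemma is a form of the local-to-global argument of~\cite{KO,AL}.

\begin{lem}\label{lem:levels}
Let $2\le k\le n$ and $\alpha_{k-2}<1$. Then
\[
 d_{k-1}\le\frac{1+\alpha_{k-2}}{1-\alpha_{k-2}}\,d_k,
 \qquad\text{and}\qquad
 \Lambda_{k-1}\le\frac{\Lambda_k}{1-\alpha_{k-2}}\quad\text{if }N_{k-1}>0.
\]
\end{lem}
\begin{proof}
Put $T=S_{k-2}$, $v=x_{k-1}$ and $u=x_k$. For the first bound, apply Lemma~\ref{lem:graph} to $f_k$ in the link of $T$, and average over $T$.

For the second, let $U(S)$ be the average of $f_{k-1}$ over the $(k-1)$-subsets of $S\in X_k$. Then $\langle f_k,U\rangle=N_{k-1}$, so
\begin{align*}
 \frac{N_{k-1}^2}{N_k}\le\|U\|_2^2
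 &=\frac{N_{k-1}}k+\frac{k-1}k\,\Ex\bigl[f_{k-1}(T\cup\{u\})f_{k-1}(T\cup\{v\})\bigr]\\
 &\le N_{k-1}-\frac{k-1}k(1-\alpha_{k-2})d_{k-1}.
\end{align*}
The last step bounds the expectation by $N_{k-2}+\alpha_{k-2}d_{k-1}$. Dividing by $N_{k-1}$ gives $(1-\alpha_{k-2})\Lambda_{k-1}\le\Lambda_k$.
\end{proof}

Put $\beta_m=\prod_{i=0}^{m-2}(1-\alpha_i)^{-1}$. The lemma gives
\begin{equation}\label{eq:rayleigh}
 \Lambda_i\le\beta_m\Lambda_j\qquad\text{for } 1\le i\le j\le m \text{ with } N_i>0 .
\end{equation}
In a one-sided $\alpha$-local spectral expander we have $\beta_n\le\beta$, and
\begin{equation}\label{eq:poincare}
 d_k\le\beta^2I[f]/n\quad(1\le k\le n),\qquad \Var f\le\beta I[f].
\end{equation}
The first bound uses $(1+\alpha)/(1-\alpha)\le(1-\alpha)^{-2}$. For the second, take $f\ne0$ of mean zero and the least $i$ with $N_i>0$. Then $\Lambda_i=i\ge1$, and \eqref{eq:rayleigh} applies with $j=n$.

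\section{Hypercontractivity from regularized witnesses}\label{sec:main}

\subsection{A logarithmic Sobolev inequality with witnesses}

All our results rest on the next theorem. It says that the entropy of $F^2$ is controlled by the energy, apart from a contribution that is visible in the links of small faces.

\begin{thm}\label{thm:lsi}
Let $0\le k\le n$ and $0\le\lambda\le1/8$. Suppose that for every face with at most $k-2$ elements, the nontrivial eigenvalues of its link graph lie in $[-\lambda,\lambda]$. Put $B=(1+8\lambda)^k$. Then for every $F:X_k\to[0,\infty)$ there is a nonnegative measure $\pi$ of total mass $\Ex F^2$, supported on faces $P$ with $|P|\le k$ and $\Ex[F^2\mid P]>0$, such that
\begin{align}
 \sum_P\pi(P)\,|P|&\le B\,\cE_k(F),\label{eq:size}\\
 \sum_P\pi(P)\log\Ex[F^2\mid P]&\ge\Ex[F^2\log F^2]-16B\,\cE_k(F).\label{eq:entropy}
\end{align}
\end{thm}

We build $\pi$ one element at a time. A single step uses Huber's function~\cite{Huber},
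\[
 \varphi(s)=s^2-(s-1)_+^2\qquad(s\ge0).
\]
It is strictly increasing, unbounded and $2$-Lipschitz, with $\varphi(0)=0$. Expanding the inequality $((s-1)_+-(s'-1)_+)^2\le(s-s')^2$ gives
\begin{equation}\label{eq:huber}
 2ss'-2(s-1)_+(s'-1)_+\le\varphi(s)+\varphi(s').
\end{equation}

\begin{defn}[Regularized split]
Let $Z$ be a nonnegative random variable on a finite probability space. If $\Ex Z>0$, let $a>0$ be the unique solution of $\Ex\varphi(Z/2a)=1/4$, and put $b=(Z-2a)_+$. If $\Ex Z=0$, put $a=b=0$. We call $(a,b)$ the \emph{split} of $Z$.
\end{defn}

The number $a$ is the amplitude of stopping, and the random variable $b$ is the amplitude of recording a witness. With $m=(Z-2a)_+$ we have $b=Z\cdot m/(m+2a)$, which is the regularization of~\cite{KP} with stopping rate $2a$.

\begin{lem}\label{lem:split}
The split of $Z$ satisfies $\Ex Z^2=a^2+\Ex b^2$ and $\Ex b^2\le\Var Z$. Moreover,
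\[
 \Ex[Z^2\log Z^2]\le a^2\log a^2+\Ex[b^2\log b^2]+16\Var Z.
\]
\end{lem}
\begin{proof}
Assume $a>0$. The identity follows from $Z^2-b^2=4a^2\varphi(Z/2a)$. Taking $s=Z/2a$ and $s'=1/2$ in \eqref{eq:huber} and averaging gives $\Ex Z\le a$. Hence $\Ex b^2=\Ex Z^2-a^2\le\Var Z$. As $a^2\le\Ex Z^2$, we also get $\Ex(Z-a)^2\le2\Var Z$.

Let $\psi(z)=z^2\log z^2-z^2$, so that $\psi'(z)=4z\log z$. With $z=Z/a$, the identity gives
\[
 \Ex[Z^2\log Z^2]-a^2\log a^2-\Ex[b^2\log b^2]
 =a^2\,\Ex\bigl[\psi(z)-\psi((z-2)_+)+1\bigr].
\]
If $z\le2$, the bracket equals $\int_1^z4y\log y\,dy\le4(z-1)^2$, because $|y\log y|\le2|y-1|$ on $[0,2]$. If $z\ge2$, it is at most
\[
 1+\int_{z-2}^z4y(y-1)\,dy=8(z-1)^2-8(z-1)+\tfrac{11}3\le8(z-1)^2 .
\]
The loss is therefore at most $8\Ex(Z-a)^2\le16\Var Z$.
\end{proof}

The next lemma is the heart of the proof. It compares the split in the neighborhood of a vertex with a single split on the whole graph. The two differ through the mean of a Lipschitz function, which the spectral bound controls.

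\begin{lem}\label{lem:contract}
Let $(u,v)$ be an edge drawn from a link graph whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$, where $\lambda\le1/8$. Let $F(u,v)\ge0$ be symmetric. For each $v$, let $(a(v),b(\cdot,v))$ be the split of $F(u,v)$ under the law of $u$ given $v$. Then
\[
 \Var a+\Ex\Var(b\mid u)\le(1+8\lambda)\,\Ex\Var(F\mid u).
\]
\end{lem}
\begin{proof}
Write $V'$ for the left side and $V=\Ex\Var(F\mid u)$. Put $G(u)=\Ex[F\mid u]$, and let $(a_0,b_0(u))$ be the split of $G(u)$ under the marginal law of $u$. We may assume $a_0>0$, since otherwise $F=0$. Define
\[
 H(u)=2a_0\,\varphi\bigl(G(u)/2a_0\bigr).
\]
Then $\Ex H=a_0/2$. Since $H$ is a $2$-Lipschitz function of $G$, we have $\Var H\le4\Var G$.

If $a(v)>0$, apply \eqref{eq:huber} with $s=F/2a(v)$ and $s'=G/2a_0$, and multiply by $2a(v)a_0$. Averaging over $u$ given $v$ yields
\[
 \Ex[FG-bb_0\mid v]\le\tfrac12a(v)a_0+a(v)\,\Ex[H(u)\mid v].
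\]
This also holds if $a(v)=0$, when both sides vanish. Averaging over $v$ and using the eigenvalue bound,
\[
 \Ex[FG]-\Ex[bb_0]-a_0\Ex a\le\Cov(a(v),H(u))\le2\lambda\sqrt{\Var a\,\Var G}.
\]
Both splits preserve the second moment, so
\begin{align*}
 V'&\le\Ex(a-a_0)^2+\Ex(b-b_0)^2
   =\Ex F^2+\Ex G^2-2\bigl(a_0\Ex a+\Ex[bb_0]\bigr)\\
   &\le\Ex(F-G)^2+4\lambda\sqrt{\Var a\,\Var G}
   \le V+2\lambda(V'+\Var G).
\end{align*}
Lemma~\ref{lem:graph} gives $\Var G\le2V$. Hence $V'\le\frac{1+4\lambda}{1-2\lambda}V\le(1+8\lambda)V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
We induct on $k$, for all complexes at once. For $k=0$, put mass $F(\varnothing)^2$ on the empty face.

Let $k\ge1$ and $V=\cE_k(F)/k$. For each $S\in X_{k-1}$, split $F(S\cup\{x\})$ under the law of $x=x_k$ given $S_{k-1}=S$. Call the result $(a(S),b_x(S))$. Then $a$ is a function on level $k-1$ of $X$, and $b_x$ is a function on level $k-1$ of the link of $x$. We claim that
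\begin{equation}\label{eq:energy-step}
 \cE_{k-1}(a)+\Ex_x\cE^x_{k-1}(b_x)\le(1+8\lambda)(k-1)V.
\end{equation}
For $k=1$ both sides vanish. For $k\ge2$, condition on $S_{k-2}$ and apply Lemma~\ref{lem:contract} with $v=x_{k-1}$ and $u=x_k$. Averaging and multiplying by $k-1$ gives \eqref{eq:energy-step}.

Both $X$ and the links of its elements satisfy the hypothesis at level $k-1$. Let $\pi_0$ and $\pi_x$ be the measures that the induction supplies for $a$ and $b_x$. Let $\widetilde\pi_x$ be the image of $\pi_x$ under $Q\mapsto Q\cup\{x\}$, and put
\[
 \pi=\pi_0+\Ex_x\widetilde\pi_x .
\]
By Lemma~\ref{lem:split}, $\pi$ has mass $\Ex a^2+\Ex b^2=\Ex F^2$, and $\Ex b^2\le V$. Thus \eqref{eq:energy-step} gives
\[
 \sum_P\pi(P)|P|\le V+B(k-1)V\le B\,\cE_k(F).
\]

We have $a(S)^2\le\Ex[F^2\mid S]$ and $b_x(S)\le F(S\cup\{x\})$. Therefore
\[
 \Ex[a^2\mid P]\le\Ex[F^2\mid P],\qquad \Ex^x[b_x^2\mid Q]\le\Ex[F^2\mid Q\cup\{x\}].
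\]
This gives the claim about the support of $\pi$. Together with the induction, \eqref{eq:energy-step} and Lemma~\ref{lem:split}, it also gives
\begin{align*}
 \sum_P\pi(P)\log\Ex[F^2\mid P]
 &\ge\Ex[a^2\log a^2]+\Ex[b^2\log b^2]-16B(k-1)V\\
 &\ge\Ex[F^2\log F^2]-16BkV.\qedhere
\end{align*}
\end{proof}

We record two consequences. First, for $F\ne0$ and $\Gamma\ge1$, combining \eqref{eq:size} and \eqref{eq:entropy} gives
\begin{equation}\label{eq:lsi-max}
 \frac{\Ex[F^2\log F^2]}{\Ex F^2}
 \le(16+\log\Gamma)B\,\frac{\cE_k(F)}{\Ex F^2}
   +\log\max_{|P|\le k}\Gamma^{-|P|}\Ex[F^2\mid P].
\end{equation}
Second, let $X$ be $\eta$-spectrally independent, let $k\ge1$, and suppose $|P|+k\le n/(16\eta)$. By \eqref{eq:two-sided}, the theorem applies at level $k$ of $X^P$ with $\lambda=2\eta/n\le1/8$, and so with
\begin{equation}\label{eq:B}
 B\le e^{16\eta k/n}.
\end{equation}

\subsection{Global hypercontractivity}\label{subsec:hyper}

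We now raise the exponent a little each time we descend one level. The maximum in \eqref{eq:lsi-max} asks for moment bounds in links, so we prove those first.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Replacing $f$ by $|f|/\gamma$, we may assume $f\ge0$ and $\gamma=1$. Then $f_j\le R^j$ for every $j$. The case $k=0$ follows from $\Ex f\le\|f\|_2\le1$, so assume $1\le k\le\rho n$. Put
\[
 k_0=\lfloor n/(32\eta)\rfloor,\qquad D=32+4q\log R,\qquad
 p_{k_0}=2,\qquad p_{j-1}=\min\Bigl\{q,\ p_j+\frac2{Dj}\Bigr\}.
\]
Since $(k_0+1)/(k+1)\ge1/(64\eta\rho)=e^{Dq/2}$, we have $k\le k_0$ and $p_k=q$.

For a face $P$ and $0\le j\le k_0$ with $|P|+j\le2k_0$, define
\[
 M(P,j)=\Ex\bigl[(R^{-2|P|}f_{|P|+j})^{p_j}\bigm|P\bigr].
\]
We show that $M(P,j)\le1$ always, and that $M(P,j-1)\le M(P,j)$ when $|P|<k_0$ and $j\ge1$. The theorem follows, since then
\[
 \|f_k\|_q^q=M(\varnothing,k)\le M(\varnothing,k_0)\le\|f\|_2^2 .
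\]

If $|P|\ge k_0$, then $f_{|P|+j}\le R^{2|P|}$, so $M(P,j)\le1$. We proceed by downward induction on $|P|$, and for fixed $P$ by downward induction on $j$. Let $|P|<k_0$. The hypothesis on $f$ gives $M(P,k_0)\le1$.

Suppose now that $j\ge1$ and $M(P,j)\le1$. We work at level $j$ of $X^P$, with
\[
 p=p_j,\qquad p'=p_{j-1},\qquad Z(S)=R^{-2|P|}f_{|P|+j}(P\cup S),\qquad F=Z^{p'/2}.
\]
We may assume $Z\ne0$. Put $N=\Ex F^2$ and $\Lambda=\cE_j(F)/N$. Since $p'\ge2$, Jensen's inequality gives
\begin{equation}\label{eq:descend}
 M(P,j-1)\le\Ex\bigl(\Ex[F\mid S_{j-1}]\bigr)^2=N(1-\Lambda/j)\le Ne^{-\Lambda/j}.
\end{equation}

Let $Q$ be a nonempty face of $X^P$ with $|Q|\le j$. The outer induction gives $M(P\cup Q,j-|Q|)\le1$. As $p'\le p_{j-|Q|}$ and $p'\le q$, it follows that $\Ex[F^2\mid Q]\le R^{2q|Q|}$. We apply \eqref{eq:lsi-max} with $\Gamma=R^{2q}$, and with $B\le2$ by \eqref{eq:B}. If $\nu$ is the probability measure with density $F^2/N$, we obtain
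\[
 \Ex_\nu\log F^2\le D\Lambda+\log\max(N,1).
\]
Put $\delta=1-p/p'$. Another application of Jensen's inequality gives
\[
 M(P,j)=\Ex Z^p=N\,\Ex_\nu F^{-2\delta}\ge Ne^{-\delta D\Lambda}\max(N,1)^{-\delta}.
\]
Note that $\delta\le\delta/(1-\delta)=(p'-p)/p\le1/(Dj)$. If $N\le1$, this shows that $M(P,j)\ge Ne^{-\Lambda/j}$. If $N>1$, we use $M(P,j)\le1$ to get
\[
 M(P,j)\ge M(P,j)^{1/(1-\delta)}\ge Ne^{-\Lambda/j}.
\]
In both cases \eqref{eq:descend} gives $M(P,j-1)\le M(P,j)$, which completes the induction.
\end{proof}

\section{KKL theorems on the top faces}\label{sec:kkl}

Theorem~\ref{thm:lsi} needs two-sided expansion, which is available only well below the top. We reach those levels by ordinary averaging, under which \eqref{eq:rayleigh} controls the ratio of energy to norm.

\subsection{Dense links and small-set expansion}

\begin{prop}\label{prop:dense}
Let $X$ be $\eta$-spectrally independent, let $0<\eps\le1$ and $L\ge1$, and let $h:X_n\to[0,1]$ be nonzero. Suppose that for some $1\le j\le n$, the quantities associated with $h$ satisfy
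\[
 N_j\ge e^{-L}\,\Ex h,\qquad \Lambda_i\le L\quad(1\le i\le j).
\]
Then some face $P$ has $|P|\le(1+\eps)L$ and $\Ex[h\mid P]\ge e^{-CL}$, where $C=C(\eta,\eps)$.
\end{prop}
\begin{proof}
Put
\[
 s=\lfloor(1+\eps)L\rfloor\ge1,\qquad \theta=\frac\eps{100\eta},\qquad
 k=\min\{j,\max\{s,\lfloor\theta n\rfloor\}\}.
\]
Suppose $k<j$. Then $k\ge\theta n/2$. For $k<i\le j$ we have $\Lambda_i/i\le1/(1+\eps)$, so $1-\Lambda_i/i\ge e^{-2L/(\eps i)}$. Hence $N_k\ge(\theta/2)^{2L/\eps}N_j$. This also holds when $k=j$. Thus
\[
 N_k\ge e^{-C_1L}\,\Ex h,\qquad C_1=C_1(\eta,\eps).
\]
If $k\le s$ we are done, since $\max h_k\ge N_k/\Ex h$.

Otherwise $k\le\theta n$. Apply Theorem~\ref{thm:lsi} to $F=h_k$, with $B\le1+\eps/3$ by \eqref{eq:B}. Jensen's inequality for the measure with density $F^2/N_k$ gives
\[
 \frac{\Ex[F^2\log F^2]}{N_k}\ge-2\log\frac{\Ex F}{N_k}\ge-2C_1L.
\]
Also $\Ex[F^2\mid P]\le\Ex[h\mid P]\le1$. So a random face $P$ drawn from $\pi/N_k$ satisfies
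\[
 \Ex|P|\le(1+\eps/3)L,\qquad \Ex\log\frac1{\Ex[h\mid P]}\le(2C_1+32)L.
\]
By Markov's inequality, $|P|\le(1+\eps)L$ with probability at least $\eps/3$. The logarithm is nonnegative, so for one such $P$ it is at most $3(2C_1+32)L/\eps$.
\end{proof}

Call $h:X_n\to[0,1]$ \emph{$r$-spread} if $\Ex[h\mid P]\le e^{-r}$ for every face with $|P|\le r$.

\begin{cor}[Small-set expansion]\label{cor:sse}
Let $X$ be $\eta$-spectrally independent, and let $h$ be $r$-spread. There is $c=c(\eta)>0$ such that, for $0\le\ell\le m\le n$ with $\beta_m<\infty$,
\[
 \|h_\ell\|_2^2\le\exp\Bigl(1-\frac{c\,r(m-\ell)}{\beta_mn}\Bigr)\Ex h .
\]
\end{cor}
\begin{proof}
Let $C_0\ge1$ be the constant of Proposition~\ref{prop:dense} for $\eps=1$. Put $c=1/(2C_0)$ and $L=cr$. Since $N_\ell\le\Ex h$, the bound is immediate if $L<1$ or $N_\ell\le e^{-L}\Ex h$.

Otherwise $N_j\ge e^{-L}\Ex h>0$ for all $\ell<j\le m$. If $\Lambda_j\le L/\beta_m$ for one of these $j$, then \eqref{eq:rayleigh} and Proposition~\ref{prop:dense} give a face with $|P|\le r$ and $\Ex[h\mid P]\ge e^{-r/2}$. This is impossible. Hence $N_{j-1}\le e^{-L/(\beta_mn)}N_j$ for all these $j$, and we multiply.
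\end{proof}

\subsection{Non-expanding sets}\label{subsec:sets}

The following dual form of small-set expansion gives both of the remaining theorems.

\begin{lem}\label{lem:dual}
Let $X$ be a one-sided $\alpha$-local spectral expander, and let $h$ be $r$-spread with $r\ge1$. Then for every $G:X_n\to\mathbb R$,
\[
 \langle h,G\rangle^2\le\frac Cr\,\Ex h\,\bigl(\|G\|_2^2+I[G]\bigr),\qquad C=C(\beta).
\]
\end{lem}
\begin{proof}
If $r\ge n$, then $h\le e^{-r}$ everywhere. So $\|h\|_2^2\le\Ex h/r$, which suffices.

Let $r<n$. Expanding $h$ and $G$ into their orthogonal martingale increments and using \eqref{eq:poincare},
\[
 |\langle h,G\rangle|\le\Ex h\,\|G\|_2+\beta\sqrt{I[G]/n}\,\sum_{k=1}^n\sqrt{d_k(h)} .
\]
In the first term, $\Ex h\le\sqrt{\Ex h/r}$ because $\Ex h\le e^{-r}$. For the sum, put $w=\lceil n/r\rceil\le2n/r$, and group the levels into blocks $n-(i+1)w<k\le n-iw$ for $i\ge0$. By Corollary~\ref{cor:sse} with $m=n$, the numbers $d_k(h)$ in block $i$ add up to at most $e^{1-ci/\beta}\Ex h$. Cauchy--Schwarz in each block gives
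\[
 \sum_{k=1}^n\sqrt{d_k(h)}\le\sqrt{w\,\Ex h}\,\sum_{i\ge0}e^{(1-ci/\beta)/2}=O_\beta\bigl(\sqrt{n\,\Ex h/r}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
For $h=\mathbf 1_A$ we have $N_n=\Ex h$ and $\Lambda_n\le t$. The first part follows from \eqref{eq:rayleigh} and Proposition~\ref{prop:dense}, with $j=n$ and $L=\beta t$.

For the second, let $A'$ consist of those $K\in A$ that contain no face $P$ with $|P|\le r$ and $\mu(A\mid P)>e^{-r}$. Then $\mathbf 1_{A'}$ is $r$-spread. Lemma~\ref{lem:dual} with $G=\mathbf 1_A$ gives
\[
 \mu(A')^2\le\frac Cr\,\mu(A')\,(1+t)\mu(A).
\]
We may assume $C\ge1$, and we take $r=2Ct/\eps$.
\end{proof}

\subsection{Arbitrary Boolean functions}\label{subsec:kkl}

As on the cube, we apply small-set expansion to the derivatives. We regard $D_xg$ as a function on the top faces of the link of $x$, and put $\cL g(K)=\sum_{x\in K}D_xg(K)$. Then
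\begin{equation}\label{eq:laplacian}
 \langle f,\cL g\rangle=n\,\Ex_x\Ex^x[D_xf\,D_xg],\qquad \langle g,\cL g\rangle=I[g].
\end{equation}
Derivatives do not commute on a general complex. The next lemma is a substitute that needs only one-sided expansion.

\begin{lem}\label{lem:bochner}
If $n\ge2$ and $\alpha_{n-2}\le\alpha$, then every $g:X_n\to\mathbb R$ satisfies
\[
 n\,\Ex_x\bigl(\Ex^x(D_xg)^2+I^x[D_xg]\bigr)\le\|\cL g\|_2^2+2\alpha(n-1)I[g].
\]
\end{lem}
\begin{proof}
Condition on $S_{n-2}$, and put $v=x_{n-1}$ and $u=x_n$. Let $W$ be the walk operator of the link graph, and put $G(v)=\Ex[g\mid v]$. Then $D_ug=g-G(v)$, $D_vg=g-G(u)$, and $\Ex[D_ug\mid u]=((1-W)G)(u)$. Writing $V=\Ex(D_ug)^2$, we find
\[
 \Ex\Var(D_ug\mid u)=V-\|(1-W)G\|_2^2,\qquad
 \Ex[D_ug\,D_vg]=V-\langle G,(1-W)G\rangle .
\]
By Cauchy--Schwarz, the second identity gives $\langle G,(1-W)G\rangle\le2V$. Hence
\[
 \Ex\Var(D_ug\mid u)-\Ex[D_ug\,D_vg]=\langle G,W(1-W)G\rangle\le\alpha\langle G,(1-W)G\rangle\le2\alpha V .
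\]
Average over $S_{n-2}$ and multiply by $n(n-1)$. The first term becomes $n\Ex_xI^x[D_xg]$, the second becomes $\|\cL g\|_2^2-I[g]$, and $V$ becomes $(n-1)I[g]$. Finally, $I[g]=n\Ex_x\Ex^x(D_xg)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kkl}]
By \eqref{eq:poincare}, the operator $\cL$ is at least $1/\beta$ on functions of mean zero. So there is $g$ with $\cL g=f-\Ex f$ and $I[g]\le\beta\Var f$. Lemma~\ref{lem:bochner} then gives
\[
 n\,\Ex_x\bigl(\Ex^x(D_xg)^2+I^x[D_xg]\bigr)\le(1+2\beta\log\beta)\Var f .
\]

Let $r\ge1$, and suppose that $|D_xf|$ is $r$-spread in the link of every element $x$. Apply Lemma~\ref{lem:dual} in each link, with $h=|D_xf|$ and $G=|D_xg|$. Taking absolute values does not increase the total influence. Since $f$ is Boolean, $n\Ex_x\Ex^x|D_xf|=2I[f]$. By \eqref{eq:laplacian} and Cauchy--Schwarz over $x$,
\[
 (\Var f)^2=\langle f,\cL g\rangle^2\le\frac Cr\cdot2I[f]\cdot(1+2\beta\log\beta)\Var f .
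\]
Thus $r\le C't$ for some $C'=C'(\beta)\ge1$.

Now take $r=2C't$. Some element $x$ must then have a face $Q$ in its link with $|Q|\le r$ and $\Inf_x(f\mid Q\cup\{x\})>e^{-r}$. We take $P=Q\cup\{x\}$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Bases of matroids}

With the uniform distribution on bases, the independence complex of a matroid has $\alpha_i=0$ for all $i$~\cite{ALOV}. Its down-up walk is the basis exchange walk. Theorems~\ref{thm:hyper}, \ref{thm:kkl} and~\ref{thm:sets} therefore hold with $\eta=\beta=1$. We also obtain a statement of Kruskal--Katona type. Write $\partial A$ for the set of $(n-1)$-element subsets of members of $A$.

\begin{cor}\label{cor:matroid}
Let $A$ be a nonempty family of bases of a rank-$n$ matroid, and let $t\ge1$ and $0<\eps\le1$. Suppose either that one exchange step from a random basis in $A$ leaves $A$ with probability at most $t/n$, or that $\mu_{n-1}(\partial A)\le(1+t/n)\mu(A)$. Then for some independent set $P$ with $|P|\le(1+\eps)t$, the family $A$ contains an $e^{-O_\eps(t)}$ fraction of the bases through $P$.
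\end{cor}
\begin{proof}
The first hypothesis says that $I[\mathbf 1_A]\le t\mu(A)$. The second implies it, since Cauchy--Schwarz gives $N_{n-1}\ge\mu(A)^2/\mu_{n-1}(\partial A)\ge(1-t/n)\mu(A)$. Apply Theorem~\ref{thm:sets}.
\end{proof}

The bound on $|P|$ is optimal up to the factor $1+\eps$. Consider the partition matroid with bases $[m]^n$, and let $A$ fix $t$ coordinates. Then $I[\mathbf 1_A]\le t\mu(A)$, but $\mu(A\mid P)\le1/m$ whenever $|P|<t$.

\subsection{Sparse complexes and spin systems}

Ramanujan complexes over a field of size $m$ are one-sided $O(m^{-1/2})$-local spectral expanders once $m\ge Cn^2$, for an absolute constant $C$~\cite{DK}. In this range all three theorems hold with absolute constants.

A distribution on $\Sigma^n$ defines a complex with top faces $\{(i,z_i):i\in[n]\}$. For such complexes our notion of spectral independence is that of~\cite{ALO}. For example, the hardcore model at fugacity at most $1-\delta$ times the uniqueness threshold has $\eta=O(1/\delta)$~\cite{CLV20}. Theorem~\ref{thm:hyper} applies to it with no dependence on the degree. So does the following statement, which allows any fixed noise rate.

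\begin{cor}\label{cor:noise}
Let $X$ be $\eta$-spectrally independent, let $0<\eps<1$, and let $\ell\le(1-\eps)n$. Suppose that $A$ is nonempty and $\mu(A\mid P)\le e^{-r}$ whenever $|P|\le r$. Start from a random face of $A$, keep $\ell$ random elements, and resample the rest. The result lies in $A$ with probability at most $e^{1-cr}$, where $c=c(\eta,\eps)>0$.
\end{cor}
\begin{proof}
The probability is $\|(\mathbf 1_A)_\ell\|_2^2/\mu(A)$. The hypothesis forces $r<n$, so for $n<4\eta/\eps$ any $c\le\eps/(4\eta)$ works. Otherwise put $m=\lfloor(1-\eps/2)n\rfloor$, so that $m-\ell\ge\eps n/4$. For $i\le m-2$ we have $\alpha_i\le2\eta/(\eps n)\le1/2$, and hence $\beta_m\le e^{4\eta/\eps}$. Apply Corollary~\ref{cor:sse}.
\end{proof}

\subsection{Necessity of the expansion assumption}

No dimension-free version of Theorem~\ref{thm:kkl} or Theorem~\ref{thm:sets} holds for $\alpha=8\log n/n$. To see this, let $n$ be large and put $s=\sqrt\alpha$. Draw a sign $\sigma$ with $\Prob[\sigma=1]=1/n$. Given $\sigma$, draw independent signs $z_1,\dots,z_n$ of mean $\sigma s$.

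After conditioning on some coordinates, the remaining $m$ coordinates have a common mean $\bar z$ and a common pairwise correlation
\[
 \kappa=\frac{s^2-\bar z^2}{1-\bar z^2}\in[0,\alpha].
\]
The nontrivial eigenvalues of the link graph are $\kappa$, $-\kappa/(m-1)$ and $-1/(m-1)$. So the complex is a one-sided $\alpha$-local spectral expander.

Let $A=\{\sum_iz_i>0\}$. Hoeffding's inequality gives $\Prob[\sigma\sum_iz_i\le2]=O(n^{-4})$. Hence $\mu(A)=(1+o(1))/n$ and $I[\mathbf 1_A]=O(n^{-3})$, so the hypotheses of both theorems hold with $t=1$. For fixed $r$ and large $n$, every face of size at most $r$ lies in a random top face with probability at least $3^{-r}$. In its link, $A$ therefore has density $O_r(1/n)$, and all conditional influences are $O_r(n^{-4})$.

\end{document}
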